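\documentclass[10pt]{amsart}
\usepackage{amsthm, amsfonts, amssymb, amsmath}
\usepackage{lmodern}
\usepackage[margin=3.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\D}{\:\mathrm{d}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}
\title[$L^p$-actions of automorphism groups of free groups]{Non-existence of proper $L^p$-actions for automorphism groups of free groups}
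\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\Aut(F_n)$ for $n\geq 4$, and $\Out(F_n)$ for $n\geq 5$, have no proper affine isometric action on an $L^p$-space, for any finite $p$. More precisely, when $n\geq 5$ the Nielsen automorphisms have bounded orbits in every such action. The main step is to show that, for $n\geq 4$, the stabilizer of a basis element in $\Aut(F_n)$ has property (T) relative to a free abelian subgroup of rank $2n-2$. This step is elementary, and it uses no computer calculation.
\end{abstract}

\maketitle

\section{Introduction}
Kazhdan's property (T) forbids a group from acting with unbounded orbits on a Hilbert space, but it may leave plenty of room on $L^p$-spaces. An affine isometric action of a Kazhdan group on $L^p$ has bounded orbits when $1\leq p\leq 2$, and also when $p$ is slightly larger than $2$ (Bader--Furman--Gelander--Monod \cite{BFGM}, with an argument of Fisher and Margulis). For large $p$ there are two opposite behaviors. Lattices in simple Lie groups of higher rank keep their fixed points for all $1<p<\infty$ \cite{BFGM}. Hyperbolic groups, whether or not they have property (T), act \emph{properly} on an $L^p$-space once $p$ is large enough (Yu \cite{Yu}; see Bourdon \cite{Bou} and Nica \cite{Nica} for other constructions). Here an action is proper if $\|g\cdot 0\|\to\infty$ as $g$ leaves the finite subsets of the group.

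The groups $\Aut(F_n)$ and $\Out(F_n)$ resemble both families. Like $\SL_n(\Z)$, they have property (T) for $n\geq 4$, by the computer-assisted proofs of Kaluba--Nowak--Ozawa \cite{KNO}, Kaluba--Kielak--Nowak \cite{KKN}, and Nitsche \cite{Nit}. On the other hand, $\Out(F_n)$ has non-elementary actions on hyperbolic graphs (Bestvina--Feighn \cite{BF}), and its cyclic subgroups are undistorted (Alibegovi\'c \cite{Ali}). It is therefore natural to ask whether Yu's theorem extends to these groups. As far as we know, this was open for every $n\geq 4$. A fixed point theorem for a bounded range of exponents cannot decide the question, even if the range grows with $n$, since one has to deal with a single group and all exponents. We show that the answer is negative.

\begin{thm}\label{main}
Let $\G$ be $\Aut(F_n)$ with $n\geq 4$, or $\Out(F_n)$ with $n\geq 5$. Then $\G$ has no proper affine isometric action on an $L^p$-space, for any $1\leq p<\infty$.
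\end{thm}

The elements responsible for this are the simplest ones. Fix a basis $x_1,\dots,x_{n-1},c$ of $F_n$. The \emph{twist subgroup} $T_n\simeq\Z^{2n-2}$ consists of the automorphisms of the form
\[
x_i\mapsto c^{k_i}\,x_i\,c^{l_i},\qquad c\mapsto c \qquad (k_i,l_i\in\Z).
\]
It is generated by Nielsen automorphisms, and it contains conjugation by $c$.

\begin{thm}\label{elliptic}
Let $\Aut(F_n)$ act by affine isometries on an $L^p$-space, where $1\leq p<\infty$. If $n\geq 4$, then conjugation by $c$ has bounded orbits. If $n\geq 5$, then the whole of $T_n$ has bounded orbits; in particular, so does every Nielsen automorphism.
\end{thm}

For $p>1$, bounded orbits yield fixed points. In this form, Theorem~\ref{elliptic} is an $L^p$ counterpart of Bridson's theorem \cite{Bri} that, for $n\geq 4$, Nielsen automorphisms have fixed points in every semisimple action of $\Aut(F_n)$ on a complete CAT(0) space. Bridson's theorem, and the earlier argument of Gersten \cite{Ger}, exploit conjugacies between elements of an abelian subgroup in order to constrain translation lengths. We use conjugacies of the same kind. However, an affine isometry of an infinite-dimensional space can have zero translation length and unbounded orbits, so we need a stronger consequence of them. Let $\Aut(F_n;c)$ denote the stabilizer of $c$.

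\begin{thm}\label{relT}
For $n\geq 4$, the pair $\big(\Aut(F_n;c),T_n\big)$ has relative property (T).
\end{thm}

Theorem~\ref{relT} is proved in Section~\ref{sec: relT}, and it fails for $n=3$ (Example~\ref{rank three}). It is not a formal consequence of property (T) for $\Aut(F_n)$, as the stabilizer has infinite index, and we make no use of \cite{KNO, KKN, Nit}. In particular, it gives a proof by hand that $\Aut(F_n)$ and $\Out(F_n)$ do not have the Haagerup property when $n\geq 4$.

The proof takes its outline from the spectral measure argument of Burger \cite{Bur} and Shalom \cite{Sha} for the pair $(\Z^2\rtimes\SL_2(\Z),\Z^2)$. In that argument the abelian subgroup is normal, and the spectral measure of an almost invariant vector is almost invariant under a group of automorphisms of the dual torus. The subgroup $T_n$ is not normal. What we have instead is that certain marginals of the spectral measure, indexed by connected graphs, are almost equal. An inequality for the signs of partial sums of six real numbers shows that this is enough.

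The reason for working in the stabilizer is that its center is infinite. Relative property (T) for a \emph{central} element controls that element in $L^p$-actions for all $p$ at once, by the methods of \cite{BFGM}. This is explained in Section~\ref{sec: central}, and Theorems~\ref{main} and \ref{elliptic} are deduced in Section~\ref{sec: actions}.

We do not settle the case of $\Out(F_4)$, nor that of the groups $\Aut(F_2)$, $\Aut(F_3)$ and $\Out(F_3)$. We also leave open whether, for some $n$, the whole group $\Aut(F_n)$ has bounded orbits in all $L^p$-actions.


\section{Central elements and actions on $L^p$-spaces}\label{sec: central}
This section concerns an arbitrary countable group $G$. We give a criterion, which involves unitary representations only, for an element of $G$ to have bounded orbits in all affine isometric actions on $L^p$-spaces. Both ingredients, the Mazur map and the use of a spectral gap against a commuting subgroup, come from \cite{BFGM}. We include the short proofs.

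\subsection{Preliminaries on relative property (T)} For a unitary representation of $G$ on $\Hil$ and a subgroup $A\leq G$, we write $\Hil^A$ for the space of $A$-invariant vectors.

\begin{defn}\label{def relT}
The pair $(G,A)$ has \emph{relative property (T)} if for each $\delta>0$ there are a finite set $S\subseteq G$ and $\e>0$ with the following property: in any unitary representation $(\pi,\Hil)$ of $G$, a unit vector $\xi$ with $\max_{s\in S}\|\pi(s)\xi-\xi\|<\e$ satisfies $\dist(\xi,\Hil^A)<\delta$.
\end{defn}

This is equivalent to the usual definition (Jolissaint \cite{Jol}), and it is the form that we shall both prove and use.

\begin{lem}\label{permanence}
Relative property (T) for $(G,A)$ is preserved by enlarging $G$, by shrinking $A$, and by conjugating $A$ in $G$. If $(G,A_1),\dots,(G,A_k)$ have relative property (T), and $A$ is a subgroup contained in the product set $A_1\cdots A_k$, then $(G,A)$ has relative property (T).
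\end{lem}

\begin{proof}
The vector of least norm in the closed convex hull of $\pi(A)\xi$ is $A$-invariant. Therefore
\[
\dist(\xi,\Hil^A)\leq\sup_{a\in A}\|\pi(a)\xi-\xi\|\leq 2\dist(\xi,\Hil^A),
\]
and we may use the middle quantity in Definition~\ref{def relT}. All the assertions now follow from the subadditivity of $g\mapsto\|\pi(g)\xi-\xi\|$.
\end{proof}

\subsection{The Mazur map} Let $L^p$ be the real or complex $L^p$-space of an arbitrary measure space, where $1<p<\infty$. The Mazur map
\[
M:L^p\to L^2,\qquad Mv=\frac{v}{|v|}\,|v|^{p/2}\quad\text{(with $Mv=0$ where $v=0$)}
\]
is a homeomorphism which preserves unit spheres. Both $M$ and $M^{-1}$ are uniformly continuous on bounded sets \cite[\S 9.1]{BL}.

\begin{lem}\label{mazur}
If $U$ is a surjective linear isometry of $L^p$, then $MUM^{-1}$ is a surjective linear isometry of $L^2$.
\end{lem}

\begin{proof}
We may assume that $p\neq 2$. Two functions $v,w\in L^p$ have disjoint supports if and only if $\|v+w\|^p+\|v-w\|^p=2\|v\|^p+2\|w\|^p$ (Lamperti \cite{Lam}), so $U$ preserves disjointness. Hence the norm-preserving homeomorphism $MUM^{-1}$ is additive on functions with disjoint supports. It also commutes with scalar multiplication. Thus it is linear on simple functions, and by continuity on all of $L^2$.
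\end{proof}

\subsection{A criterion for bounded orbits} An affine isometric action of $G$ has the form $g\cdot v=\pi(g)v+b(g)$, where $\pi$ is a representation by linear isometries and $b(gh)=b(g)+\pi(g)b(h)$. A subgroup has bounded orbits precisely when $b$ is bounded on it.

\begin{prop}\label{criterion}
Let $z$ be a central element of $G$, and assume that $(G,\la z\ra)$ has relative property (T). Then $\la z\ra$ has bounded orbits in every affine isometric action of $G$ on an $L^p$-space, $1\leq p<\infty$.
\end{prop}

\begin{proof}
Assume first that $p>1$. By the mean ergodic theorem, the averages $\frac1k\sum_{j=1}^k\pi(z^j)$ converge strongly to a projection $Q$ onto the $\pi(z)$-invariant vectors. We have $\|Q\|\leq 1$ and $Q\pi(z)=Q$, and $Q$ commutes with $\pi(G)$.

We claim that there are a finite set $S\subseteq G$ and $\kappa>0$ such that
\begin{align}\label{gap}
\max_{s\in S}\|\pi(s)v-v\|\geq\kappa\|v\|\qquad (v\in\ker Q).
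\end{align}
Choose $\delta>0$ so that $M^{-1}$ sends $\delta$-close vectors of the unit ball of $L^2$ to vectors at distance less than $\frac12$. Let $S$ and $\e$ be given by Definition~\ref{def relT}. Choose $\kappa>0$ so that $M$ sends $\kappa$-close unit vectors to vectors at distance less than $\e$. Suppose that a unit vector $v\in\ker Q$ violates \eqref{gap}. By Lemma~\ref{mazur}, $M\pi(\cdot)M^{-1}$ is a unitary representation, or an orthogonal one which we may complexify. In this representation each $s\in S$ moves $Mv$ by less than $\e$. So $Mv$ is within $\delta$ of its orthogonal projection $\eta$ on the $z$-invariant vectors. The vector $w=M^{-1}\eta$ is $\pi(z)$-invariant, and $\|v-w\|<\frac12$. But then $\|v\|=\|(1-Q)(v-w)\|<1$, a contradiction. This proves \eqref{gap}.

Expanding $b(gz^k)=b(z^kg)$, we get
\begin{align}\label{commute}
\big(1-\pi(g)\big)\,b(z^k)=\big(1-\pi(z^k)\big)\,b(g)\qquad (g\in G,\; k\in\Z).
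\end{align}
Applying $Q$ to this identity shows that $Qb(z)$ is $\pi(G)$-invariant. Suppose that $Qb(z)\neq 0$. As $L^p$ is smooth, $Qb(z)$ has a unique norming functional $\ell$ of norm one. By uniqueness $\ell$ is $G$-invariant, and so $\ell\circ Q=\ell$. Then $\chi=\mathrm{Re}\,\ell\circ b$ is a homomorphism $G\to\R$ with $\chi(z)=\|Qb(z)\|>0$. For small $t>0$, the characters $\exp(it\chi)$ are non-trivial on $z$, and they converge to the trivial character as $t\to 0$. This contradicts relative property (T).

Thus $Qb(z)=0$, and therefore $b(z^k)\in\ker Q$ for all $k$. Now \eqref{gap} and \eqref{commute} give
\[
\sup_{k\in\Z}\|b(z^k)\|\leq\frac{2}{\kappa}\,\max_{s\in S}\|b(s)\|.
\]

Finally, let $p=1$. The distance of an $L^1$-space is a kernel of conditionally negative type. Hence there is an affine isometric action of $G$ on a Hilbert space whose cocycle $b'$ satisfies $\|b'(g)\|^2=\|b(g)\|_1$ for all $g$ (see \cite[\S2.10]{BHV}), and the case $p=2$ applies.
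\end{proof}

\begin{rem}
Centrality cannot be dropped. An infinite hyperbolic Kazhdan group has property (T) relative to each of its cyclic subgroups, and yet it acts properly on an $L^p$-space.
\end{rem}


\section{Twists and graphs}\label{sec: twists}
We now describe the relations in $\Aut(F_n;c)$ that make up for the non-normality of $T_n$. Put $m=n-1$. We regard $\Aut(F_m)$, the automorphism group of $\la x_1,\dots,x_m\ra$, as a subgroup of $\Aut(F_n;c)$. Automorphisms are composed from right to left.

\subsection{Half-edges} Think of each letter $x_i$ as an oriented edge, made of an initial half $i^-$ and a terminal half $i^+$. Let
\[
H=\{1^-,1^+,\dots,m^-,m^+\}
\]
be the set of half-edges. For $v\in\Z^H$, define $\tau_v\in\Aut(F_n;c)$ by
\[
\tau_v(x_i)=c^{-v(i^-)}\,x_i\,c^{v(i^+)}.
\]
Then $v\mapsto\tau_v$ is an isomorphism from $\Z^H$ onto $T_n$. For $I\subseteq H$, we write $\tau_I$ for the twist given by the indicator function of $I$, and we abbreviate $\tau_{\{h\}}$ to $\tau_h$. The $\tau_h$ are Nielsen automorphisms, while $\tau_H$ is the inner automorphism $w\mapsto c^{-1}wc$. In particular, $\tau_H$ is central in $\Aut(F_n;c)$.

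\subsection{Connected partitions} Let $P=(I_1,\dots,I_k)$ be an ordered partition of $H$ into non-empty classes. The \emph{graph of $P$} has the classes as its vertices. For each $i$ it has an edge labelled $x_i$, running from the class of $i^-$ to the class of $i^+$. We say that $P$ is \emph{connected} if its graph is connected. Reordering the classes, or merging two of them, preserves connectedness.

\begin{prop}\label{conjugacy}
Let $P=(I_1,\dots,I_k)$ and $P'=(I'_1,\dots,I'_k)$ be connected partitions with the same number of classes. Then there is $\phi_{P,P'}\in\Aut(F_m)$ such that
\[
\phi_{P,P'}\;\tau_{I_j}\;\phi_{P,P'}^{-1}=\tau_{I'_j}\qquad (j=1,\dots,k).
\]
\end{prop}

\begin{proof}
Let $v\in\Z^H$ take the constant value $v_j$ on each class $I_j$. If $w\in F_m$ is the word read along a path from $I_a$ to $I_b$ in the graph of $P$, then
\begin{align}\label{path}
\tau_v(w)=c^{-v_a}\,w\,c^{v_b},
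\end{align}
because the powers of $c$ cancel at each intermediate vertex.

Choose a maximal tree in the graph. Let $y_j$ be the word read along the tree from $I_1$ to $I_j$, so that $y_1=1$. For each edge $x_i$ outside the tree, say from $I_a$ to $I_b$, form the word $y_ax_iy_b^{-1}$, and list these words as $u_1,\dots,u_{m-k+1}$. A tree edge from $I_a$ to $I_b$ has label $y_a^{-1}y_b$. Hence the $m$ elements
\[
y_2,\dots,y_k,\;u_1,\dots,u_{m-k+1}
\]
generate $F_m$, and so they form a basis. By \eqref{path},
\[
\tau_v(y_j)=c^{-v_1}\,y_j\,c^{v_j},\qquad \tau_v(u_l)=c^{-v_1}\,u_l\,c^{v_1}.
\]
These formulas depend on $v_1,\dots,v_k$ but not on the partition. We let $\phi_{P,P'}$ be the automorphism which sends the basis constructed from $P$ to the basis constructed from $P'$.
\end{proof}

\begin{ex}\label{two classes}
Let $h$ and $h'$ be halves of different edges. The two-class partitions with first class $\{h'\}$, respectively $\{h,h'\}$, are both connected. So $\tau_{h'}$ is conjugate to $\tau_h\tau_{h'}$.
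\end{ex}

\begin{ex}\label{trees}
Let $m=3$. A connected partition into four classes has a tree as its graph, and we call it a \emph{tree partition}. There are two shapes. Writing the three edges as $\{h_1,\bar h_1\}$, $\{h_2,\bar h_2\}$, $\{h_3,\bar h_3\}$, in any order and with any orientations, we have the \emph{stars}
\[
\{h_1\},\quad\{h_2\},\quad\{h_3\},\quad\{\bar h_1,\bar h_2,\bar h_3\}
\]
and the \emph{paths}
\[
\{h_1\},\quad\{\bar h_1,h_2\},\quad\{\bar h_2,h_3\},\quad\{\bar h_3\}.
\]
\end{ex}


\section{Relative property (T) for the twist subgroup}\label{sec: relT}
The essential case of Theorem~\ref{relT} is $n=4$. Until the proof of the general case, $H$ is the set of six half-edges. For a function $\theta$ on $H$ with values in $\R$ or in $\R/\Z$, and for $I\subseteq H$, we put $\theta_I=\sum_{h\in I}\theta_h$.

\subsection{An inequality for signs} For real numbers $u$ and $u'$, let
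\[
f(u,u')=
\begin{cases}
\phantom{-}4 & \text{if $u$ and $u'$ are non-zero and have the same sign,}\\
-2 & \text{if $u$ and $u'$ are non-zero and have opposite signs,}\\
\phantom{-}1 & \text{if exactly one of $u$ and $u'$ is zero,}\\
\phantom{-}0 & \text{if $u=u'=0$.}
\end{cases}
\]
Call a quadruple of real numbers \emph{balanced} if two of its entries are positive and the other two are negative.

\begin{lem}\label{signs} Let $u_1,\dots,u_k$ be real numbers with sum zero, and put $\Sigma=\sum_{i<j}f(u_i,u_j)$.
\begin{itemize}
\item[i)] If $k=3$, then $\Sigma=0$.
\item[ii)] If $k=4$, then $\Sigma=0$ when the quadruple is zero or balanced, and $\Sigma\geq 2$ otherwise.
\end{itemize}
\end{lem}

\begin{proof}
The value of $\Sigma$ is unchanged by permuting the entries, or by changing all their signs. The non-zero sign patterns for $k=3$ are then $(+,-,-)$ and $(+,-,0)$, which give $4-2-2=0$ and $-2+1+1=0$. For $k=4$ they are
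\[
(+,+,-,-),\qquad(+,-,-,-),\qquad(+,-,-,0),\qquad(+,-,0,0),
\]
which give $0$, $6$, $3$ and $2$, respectively.
\end{proof}

The next lemma says that $\Sigma$ cannot vanish for all tree partitions at the same time.

\begin{lem}\label{six}
Let $\theta\in\R^H$ be non-zero, with $\theta_H=0$. Then there is a tree partition $(I_1,\dots,I_4)$ for which $(\theta_{I_1},\dots,\theta_{I_4})$ is neither zero nor balanced.
\end{lem}

\begin{proof}
Suppose that every tree partition gives a zero or a balanced quadruple. If $\theta_h\neq0$, then all stars with $\{h\}$ as a class give balanced quadruples, so $\theta$ is non-zero on the four halves of the other two edges. Using this twice, we see that $\theta$ is nowhere zero. As every tree partition has a singleton class, all the quadruples are balanced.

In particular, the three singletons of a star never have the same sign. So there is an edge on which $\theta$ takes two positive values $a,a'$, and there is an edge on which $\theta$ takes two negative values $-b,-b'$. Let $d,d'$ be the values on the remaining edge.

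Assume that $d$ and $d'$ have the same sign. After replacing $\theta$ by $-\theta$ and renaming, if necessary, they are positive. Since $\theta_H=0$, there are stars with quadruples
\[
(a,\;d,\;-b,\;b-a-d),\qquad (a',\;d',\;-b',\;b'-a'-d').
\]
Both are balanced, so $a+d>b$ and $a'+d'>b'$. Adding these inequalities gives $\theta_H>0$, a contradiction.

Assume now that $d$ and $d'$ have opposite signs, say $d>0>d'$. There are paths with quadruples
\[
(a,\;a'-b,\;-b'+d',\;d),\qquad(-b',\;-b+a',\;a+d,\;d').
\]
In the first quadruple both ends are positive, so $a'-b<0$. In the second both ends are negative, so $a'-b>0$. This is again a contradiction.
\end{proof}

Define
\begin{align}\label{Psi}
\Psi(\theta)=\sum_{(I_1,\dots,I_4)}\;\sum_{i<j}f(\theta_{I_i},\theta_{I_j}),
\end{align}
where the first sum is over all tree partitions. Lemma~\ref{signs} ii) and Lemma~\ref{six} yield:

\begin{cor}\label{positivity}
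We have $\Psi(0)=0$, and $\Psi(\theta)\geq 2$ for every non-zero $\theta\in\R^H$ with $\theta_H=0$.
\end{cor}

\subsection{Spectral measures of almost invariant vectors} Let $S\subseteq\Aut(F_4;c)$ be the finite set consisting of the six twists $\tau_h$, together with one automorphism $\phi_{P,P'}$ for each pair of partitions as in Proposition~\ref{conjugacy}.

\begin{thm}\label{quantitative}
There is a constant $C$ such that, for every unitary representation $(\pi,\Hil)$ of $\Aut(F_4;c)$ and every $\xi\in\Hil$, we have
\begin{align}\label{estimate}
\dist(\xi,\Hil^{T_4})^2\leq C\,\|\xi\|\,\sum_{s\in S}\|\pi(s)\xi-\xi\|.
\end{align}
\end{thm}

\begin{proof}
We first treat the case when the central element $\tau_H$ acts by a scalar. Let $\xi$ be a unit vector, and put $\e=\max_{s\in S}\|\pi(s)\xi-\xi\|\leq 2$. Below, the constants implicit in $O(\cdot)$ are absolute.

Let $\mu$ be the spectral measure of $\xi$ for $T_4$. This is the probability measure on $(\R/\Z)^H$ determined by
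\[
\la\pi(\tau_v)\xi,\xi\ra=\int\exp\Big(2\pi i\sum_{h\in H} v(h)\,\theta_h\Big)\D\mu(\theta)\qquad(v\in\Z^H).
\]
As $\dist(\xi,\Hil^{T_4})^2=1-\mu(\{0\})$, we have to show that $1-\mu(\{0\})=O(\e)$.

\smallskip
\emph{Step 1: the marginals.} For a partition $P=(I_1,\dots,I_k)$, let $\mu_P$ be the image of $\mu$ under the homomorphism $\theta\mapsto(\theta_{I_1},\dots,\theta_{I_k})$. It is the joint spectral measure of $\xi$ for the commuting unitaries $\pi(\tau_{I_1}),\dots,\pi(\tau_{I_k})$. Let $P$ and $P'$ be connected partitions with $k$ classes. By Proposition~\ref{conjugacy}, $\mu_{P'}$ is the joint spectral measure, for these same unitaries, of the unit vector $\pi(\phi_{P,P'})^{-1}\xi$. This vector is within $\e$ of $\xi$, so the Borel functional calculus gives
\begin{align}\label{mu marginals}
\|\mu_P-\mu_{P'}\|\leq 2\e.
\end{align}
Here the norm of a signed measure is the supremum of its integrals against Borel functions with values in $[-1,1]$.

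\smallskip
\emph{Step 2: symmetrization.} Let $\nu$ be the law of $\theta-\theta'$, where $\theta$ and $\theta'$ are independent with law $\mu$, and define $\nu_P$ as above. Then $\nu_P$ is the convolution of $\mu_P$ with its reflection, so \eqref{mu marginals} implies that
\begin{align}\label{nu marginals}
\|\nu_P-\nu_{P'}\|\leq 4\e.
\end{align}
Since $\pi(\tau_H)$ is a scalar, $\theta_H$ is $\mu$-almost everywhere constant. Hence $\theta_H=0$ holds $\nu$-almost everywhere.

Let $U$ be the set of those $\theta\in(\R/\Z)^H$ which satisfy $\theta_H=0$, and whose coordinates all have representatives in $(-\frac1{12},\frac1{12})$. For each $h\in H$ we have
\[
\int|\exp(2\pi i\theta_h)-1|^2\D\mu(\theta)=\|\pi(\tau_h)\xi-\xi\|^2\leq\e^2.
\]
By Chebyshev's inequality, outside a set of $\mu$-measure $O(\e^2)$ all the coordinates have representatives in $(-\frac1{24},\frac1{24})$. Therefore
\begin{align}\label{small}
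1-\nu(U)=O(\e^2)=O(\e).
\end{align}

\smallskip
\emph{Step 3: $\nu$ has a large atom at $0$.} We define $f$ on $(\R/\Z)^2$ by using representatives in $(-\frac12,\frac12]$, and then $\Psi$ on $(\R/\Z)^H$ by the formula \eqref{Psi}. For $\theta\in U$, any partial sum of the six representatives has absolute value less than $\frac12$. So the representative of $\theta_I$ is the sum of the representatives of the $\theta_h$ with $h\in I$, and the six representatives add up to $0$ in $\R$. Thus Lemma~\ref{signs} and Corollary~\ref{positivity} apply on $U$.

Let $I$ and $J$ be two classes of a tree partition, and let $K$ be the union of the other two classes. The three partitions $(I,J,K)$, $(J,K,I)$ and $(K,I,J)$ are connected. By \eqref{nu marginals}, the three integrals
\[
\int f(\theta_I,\theta_J)\D\nu,\qquad\int f(\theta_J,\theta_K)\D\nu,\qquad\int f(\theta_K,\theta_I)\D\nu
\]
agree up to $O(\e)$. By Lemma~\ref{signs} i), the sum of their integrands vanishes on $U$, so by \eqref{small} the sum of the three integrals is $O(\e)$. Consequently, each of them is $O(\e)$. Summing over the terms of \eqref{Psi}, we obtain
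\[
\int\Psi\D\nu=O(\e).
\]
The function $\Psi$ is bounded by an absolute constant, it vanishes at $0$, and it is at least $2$ on $U\setminus\{0\}$. Using \eqref{small} once more, we conclude that
\[
\nu(\{0\})\geq 1-C_1\e
\]
for an absolute constant $C_1\geq 1$.

\smallskip
\emph{Step 4: $\mu$ has a large atom at $0$.} We may assume that $C_1\e<\frac14$, as otherwise $1-\mu(\{0\})\leq 4C_1\e$ trivially. We have
\[
\nu(\{0\})=\sum_{\omega}\mu(\{\omega\})^2\leq\max_\omega\mu(\{\omega\}),
\]
so there is a point $\omega\in(\R/\Z)^H$ with $\mu(\{\omega\})\geq1-C_1\e>\frac34$. Fix $h\in H$, let $h'$ be a half of another edge, and apply \eqref{mu marginals} to the two partitions of Example~\ref{two classes}. We find that the $\mu$-laws of $\theta_{h'}$ and of $\theta_h+\theta_{h'}$ differ by at most $2\e<\frac12$ on each Borel set. The first law gives mass more than $\frac34$ to the point $\omega_{h'}$, and the second gives mass more than $\frac34$ to the point $\omega_h+\omega_{h'}$. So these two points coincide, that is, $\omega_h=0$. As $h$ was arbitrary, $\omega=0$.

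This proves \eqref{estimate}, with $C=4C_1$, whenever $\pi(\tau_H)$ is a scalar.

\smallskip
\emph{Step 5: arbitrary representations.} We may assume that $\Hil$ is separable, by passing to the subrepresentation generated by $\xi$. The unitary $\pi(\tau_H)$ commutes with the image of $\pi$. Its spectral decomposition gives a direct integral $\pi=\int^\oplus\pi_t\D\lambda(t)$, in which each $\pi_t(\tau_H)$ is a scalar. The projection onto $\Hil^{T_4}$ decomposes into the projections onto the spaces $\Hil_t^{T_4}$. Writing $\xi=(\xi_t)$, and using the case already proved, we get
\begin{align*}
\dist(\xi,\Hil^{T_4})^2&=\int\dist(\xi_t,\Hil_t^{T_4})^2\D\lambda(t)\\
&\leq C\sum_{s\in S}\int\|\xi_t\|\,\|\pi_t(s)\xi_t-\xi_t\|\D\lambda(t)\leq C\,\|\xi\|\sum_{s\in S}\|\pi(s)\xi-\xi\|,
\end{align*}
the last step being the Cauchy--Schwarz inequality.
\end{proof}

\begin{rem}
Step 2 amounts to replacing $\pi$ by $\pi\otimes\bar\pi$ in order to remove the central character. The same device is used in Serre's theorem on property (T) for central extensions \cite[\S1.7]{BHV}.
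\end{rem}

\begin{proof}[Proof of Theorem~\ref{relT}]
The case $n=4$ follows from Theorem~\ref{quantitative}. For $n>4$, each choice of three letters among $x_1,\dots,x_{n-1}$ gives an embedding of $\Aut(F_4;c)$ into $\Aut(F_n;c)$, the other letters being fixed. The abelian group $T_n$ is the product of the corresponding copies of $T_4$. We conclude by Lemma~\ref{permanence}.
\end{proof}

\begin{ex}\label{rank three}
Theorem~\ref{relT} does not hold for $n=3$. This can be seen by means of a representation from Grunewald--Lubotzky \cite{GL}. Let $N\leq F_3$ be the index two subgroup consisting of the words with even exponent sum in $x_2$, and let $\Lambda\leq\Aut(F_3)$ be the stabilizer of $N$, a subgroup of finite index. Conjugation by $x_2$ induces an involution of $H_1(N,\Z)$. Its $(-1)$-eigenlattice has the basis
\[
[x_1]-[x_2x_1x_2^{-1}],\qquad[c]-[x_2cx_2^{-1}].
\]
The action on this lattice is a homomorphism $\Lambda\to\GL_2(\Z)$, under which the twist $x_1\mapsto x_1c$ becomes a unipotent matrix of infinite order. Now $\GL_2(\Z)$ is virtually free, so it acts properly on a Hilbert space. Inducing from $\Lambda$, we get an affine isometric action of $\Aut(F_3)$ on a Hilbert space in which $T_3$ has unbounded orbits. If $b$ is its cocycle, then the positive definite functions $\exp(-t\|b(\cdot)\|^2)$ tend to $1$ pointwise as $t\to0$, but not uniformly on $T_3$. This rules out relative property (T).
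\end{ex}


\section{Bounded orbits for Nielsen automorphisms}\label{sec: actions}
Theorem~\ref{relT} and Proposition~\ref{criterion} apply directly to conjugation by $c$. A Nielsen automorphism is not central in $\Aut(F_n;c)$, but with one more letter we can place a copy of $\Aut(F_4;c)$ inside its centralizer. For a systematic study of these centralizers, and for the consequences concerning translation lengths, see Rodenhausen--Wade \cite{RW}. We need only one relation.

\subsection{The centralizer of a Nielsen automorphism} Let $F_5$ have the basis $x_1,x_2,x_3,c,t$. Let $z$ be the Nielsen automorphism $t\mapsto ct$, and let $Z$ be the centralizer of $z$ in $\Aut(F_5)$. Here and below, basis letters that are not mentioned are fixed.

\begin{prop}\label{centralizer}
The pair $(Z,\la z\ra)$ has relative property (T).
\end{prop}

\begin{proof}
Embed $\Aut(F_4;c)$ into $\Aut(F_5)$ by fixing $t$. The image commutes with $z$, so $(Z,T_4)$ has relative property (T) by Theorem~\ref{relT}. Consider the automorphisms
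\[
\alpha:x_1\mapsto cx_1,\qquad\beta:x_1\mapsto x_1c,\qquad\psi:\;c\mapsto x_1cx_1^{-1},\;\;t\mapsto x_1t.
\]
We have $\alpha,\beta\in T_4$. We also have $\psi\in Z$, since $\psi z$ and $z\psi$ both send $c$ to $x_1cx_1^{-1}$ and $t$ to $x_1ct$. Applying $\psi^{-1}$, $\alpha$ and $\psi$ in turn, we find:
\begin{align*}
x_1&\;\mapsto\;x_1\;\mapsto\;cx_1\;\mapsto\;x_1c,\\
c&\;\mapsto\;x_1^{-1}cx_1\;\mapsto\;x_1^{-1}cx_1\;\mapsto\;c,\\
t&\;\mapsto\;x_1^{-1}t\;\mapsto\;x_1^{-1}c^{-1}t\;\mapsto\;c^{-1}t.
\end{align*}
In other words, $\psi\alpha\psi^{-1}=\beta z^{-1}$. As $\beta$ commutes with $z$, it follows that
\[
z^k=\beta^k\cdot\psi\alpha^{-k}\psi^{-1}\qquad(k\in\Z).
\]
Thus $\la z\ra$ is contained in the product set $T_4\cdot\psi T_4\psi^{-1}$, and Lemma~\ref{permanence} applies.
\end{proof}

\subsection{Actions on $L^p$-spaces} The two remaining theorems of the introduction now follow.

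\begin{proof}[Proof of Theorem~\ref{elliptic}]
Let $n\geq4$. The inner automorphism $\tau_H$ is central in $\Aut(F_n;c)$, and it belongs to $T_n$. By Theorem~\ref{relT}, the pair $\big(\Aut(F_n;c),\la\tau_H\ra\big)$ has relative property (T). Applying Proposition~\ref{criterion} to the restriction of the given action to $\Aut(F_n;c)$, we see that $\tau_H$ has bounded orbits.

Let $n\geq5$. Restrict the action to $Z\leq\Aut(F_5)\leq\Aut(F_n)$. By Propositions~\ref{criterion} and \ref{centralizer}, $z$ has bounded orbits. Every Nielsen automorphism is conjugate to $z$, by an automorphism which permutes and inverts basis letters, so it has bounded orbits as well. Finally, $T_n$ is the product of the $2n-2$ cyclic groups $\la\tau_h\ra$, and $g\mapsto\|b(g)\|$ is subadditive. Hence the cocycle $b$ is bounded on $T_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
In a proper action, an element with bounded orbits has finite order. Conjugation by $c$ has infinite order in $\Aut(F_n)$, and this settles the case of $\Aut(F_n)$ for $n\geq4$. An action of $\Out(F_n)$ can be viewed as an action of $\Aut(F_n)$. For $n\geq5$, a Nielsen automorphism has bounded orbits in this action. Its image in $\Out(F_n)$ has infinite order, since it acts on $\Z^n$ by an elementary matrix.
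\end{proof}

The conclusions pass to subgroups of finite index.

\begin{cor}
Let $n\geq5$, and let $\Lambda$ be a finite-index subgroup of $\Aut(F_n)$. Then $\Lambda\cap T_n$ has bounded orbits in every affine isometric action of $\Lambda$ on an $L^p$-space, $1\leq p<\infty$. Consequently, if a discrete group $\Delta$ acts properly on some $L^p$-space, then every homomorphism $\Lambda\to\Delta$ is trivial on a finite-index subgroup of $T_n$.
\end{cor}

\begin{proof}
An affine isometric action of $\Lambda$ on $E=L^p$ induces an affine isometric action of $\Aut(F_n)$ on $\ell^p(\Aut(F_n)/\Lambda,E)$, which is again an $L^p$-space. Evaluation at the trivial coset is a $\Lambda$-equivariant contraction onto $E$. So the first assertion follows from Theorem~\ref{elliptic}. For the second, note that the image of $\Lambda\cap T_n$ in $\Delta$ has bounded orbits in a proper action, and is therefore finite.
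\end{proof}

\begin{ex}
Let $B$ be any group containing an element $c$ of infinite order. An element of $\Aut(F_4;c)$ sends each $x_i$ to a word in $x_1,x_2,x_3,c$. The same words define an automorphism of the free product $B*\la x_1,x_2,x_3\ra$ which fixes $B$. This gives a homomorphism $\Aut(F_4;c)\to\Aut(B*F_3)$, under which $\tau_H$ has infinite order. By Theorem~\ref{relT} and Proposition~\ref{criterion}, the group $\Aut(B*F_3)$ has no proper affine isometric action on an $L^p$-space, for any $1\leq p<\infty$.
\end{ex}

\end{document}
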